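# Elimination of unbounded quantifiers in free groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kharlampovich and Myasnikov gave an algorithm that reduces any first-order formula over a free group to a Boolean combination of ∃∀-formulas. We show that the output can be chosen so that all its quantifiers may be restricted to the generators and the prefixes of the free variables. No quantification over the infinite group remains. Consequently, every definable set in a free group is recognizable in logarithmic space. The main ingredient is an elementary recursive bound on witnesses of conjunctive ∃∀-formulas, with a self-contained combinatorial proof.

## 1. Introduction

Let $F=F(\Sigma)$ be a free group with $2\le|\Sigma|<\infty$. The elements of $\Sigma$ are constants of the language, and elements of $F$ are identified with reduced words. A *conjunctive ∃∀-formula* has the form

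$$\theta(P)=\exists X\,\forall Y\,\big(U(P,X)=1\ \wedge\ V(P,X,Y)\ne1\big).\tag{1}$$

Here $U=1$ and $V=1$ are finite systems of equations, and $V\neq1$ is the negation of $V=1$. A function is *elementary* if it is computable in time bounded by a tower of exponentials of fixed height.

### Known results

Sela [5] and Kharlampovich–Myasnikov [2] proved that every formula over $F$ is equivalent to a Boolean combination of ∃∀-formulas. These can be taken to be conjunctive [3, Theorem 4]. We start from the effective version.

**Theorem KM** ([1], Theorem 1 and the final paragraph). *There is an algorithm which, given a formula over $F$, finds an equivalent Boolean combination of conjunctive ∃∀-formulas.*

The same holds for non-elementary torsion-free hyperbolic groups. Quantifier elimination for these groups is due to Sela [5], the conjunctive form is in [3, §6], and decidability and effectiveness are in [4].

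In all these results, two blocks of quantifiers still range over the whole group. The existential theory of $F$ is in PSPACE (see [10]), but I know of no earlier complexity bound for membership in an arbitrary definable set.

### New results

For a tuple $p$ in $F$, let $\operatorname{Pref}(p)$ be the finite set consisting of $1$, the elements of $\Sigma$, and the prefixes of the entries of $p$.

**Theorem 1.** *There is an algorithm which, given a first-order formula $\varphi(P)$, finds a Boolean combination $\Psi(P)$ of conjunctive ∃∀-formulas such that the following are equivalent for every tuple $p$ in $F$:*

1. *$F\models\varphi(p)$;*
2. *$F\models\Psi(p)$;*
3. *$\Psi(p)$ is true when all its quantifiers are restricted to $\operatorname{Pref}(p)$.*

Theorem KM is the equivalence of 1 and 2. Clause 3 is new. As a simple example, $p$ is a square if and only if $p=(vu^{-1})^2$ for some prefixes $u,v$ of $p$.

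A *$p$-piece* is a single letter or a factor (contiguous subword) of some $p_i^{\pm1}$. The *norm* $\|w\|=\|w\|_p$ of a reduced word is the least number of $p$-pieces whose concatenation is $w$. The norm of a tuple is the sum of the norms of its entries.

**Theorem 2.** *From a formula (1) one can compute, in elementary time, a number $K$ with the following property. Whenever $F\models\theta(p)$, the existential quantifier has a witness $X$ with $\|X\|_p\le K$.*

The constant $K$ does not depend on $p$. The proof uses neither Theorem KM nor Makanin's algorithm.

**Corollary 3.**

*(a) Membership of a tuple of reduced words in any fixed definable subset of $F^r$ is decidable in logarithmic space, hence in polynomial time. It is even decidable by logspace-uniform circuits of constant depth and polynomial size.*

*(b) Truth of conjunctive ∃∀-sentences in $F$ is decidable in elementary time. In particular, so is inclusion between Diophantine sets.*

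*(c) No algorithm as in Theorem 1 or Theorem KM runs in elementary time.*

For hyperbolic groups we bound the universal block only.

**Theorem 4.** *Let $\Gamma=\langle\Sigma\rangle$ be a non-elementary torsion-free hyperbolic group. Every formula over $\Gamma$ is effectively equivalent to a Boolean combination of formulas (1) whose meaning is unchanged when $Y$ is restricted to $\operatorname{Pref}(P,X)$. Here prefixes are taken in arbitrarily chosen geodesic words.*

### Sources of the ideas

Expressing solutions through pieces of the parameters goes back to Sela's analysis of rigid and solid solutions [6] and to the cut equations of Kharlampovich and Myasnikov (see [3, §3]). The purely existential case, Corollary 12, is close to that work. The additional difficulty in Theorem 2 is to shorten $X$ while keeping $V$ unsolvable.

Lemma 8 adapts an argument of Plandowski and Rytter [7]. Lemma 9 adapts Bulitko's bound on the exponent of periodicity (see [8]). Factoring a solution at copies of the words around its cuts is an idea of Plandowski [9] (see also [10]). The last step in the proof of Theorem 2 is Merzlyakov's argument [11].

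## 2. Cuts and patterns

We work in $\widehat F=F(\Sigma\cup S)$, where $S$ is a countably infinite set of new letters. We append $\Sigma$ to the parameters, which changes neither $\operatorname{Pref}(p)$ nor the norm. Thus **all systems in §§2–6 are constant-free**. The *size* of a system is its number of variables, including parameters, plus the total length of its equations.

A word $w$ has *positions* $0,\dots,|w|$, and $w[x,y]$ denotes the factor between positions $x\le y$. An occurrence $[x,y]$ *contains* a position $z$ if $x\le z\le y$, and *straddles* it if $x<z<y$.

The norm has the following properties.

- **(N1)** It is invariant under inversion, does not increase on passing to factors, and is subadditive under group multiplication.
- **(N2)** If $uv$ is reduced as written, then $\|uv\|\ge\|u\|+\|v\|-1$.
- **(N3)** A word with $j$ disjoint factors of norm $L$ has norm at least $j(L-1)$.

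For (N3), note that each such factor straddles at least $L-1$ break points of an optimal factorization.

Put $\kappa(n)=4n^2$.

**Lemma 5.** *Let $\mathbf w$ be a solution, in a free group, of a system of size at most $n$. There are at most $\kappa(n)$ positions in the entries of $\mathbf w$, called* cuts, *which include both ends of every entry and have the following property.*

*Suppose that each segment $[x,y]$ between two cuts of one entry is assigned an element $T[x,y]$ of a group, so that:*

- **(T1)** *$T[x,z]=T[x,y]\,T[y,z]$ whenever $x\le y\le z$;*
- **(T2)** *segments spelling equal words get equal values, and segments spelling inverse words get inverse values.*

*Then the values assigned to the whole entries solve the system.*

*Proof.* An equation of length $l$ gives a closed path in the Cayley tree, made of $l$ geodesics. In the subtree that they span, call their endpoints and the branch points *nodes*. There are at most $2l$ nodes. Cut each entry wherever a corresponding geodesic meets a node. Together with the ends of the entries, this gives at most $2n^2+2n\le\kappa(n)$ cuts.

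By (T2), each oriented arc between adjacent nodes gets a well-defined value, and reversing the arc inverts the value. The product of these values along a closed path in a tree is trivial. By (T1), this is the required equation. ∎

Usually $T$ will be a function of reduced words with $T(u^{-1})=T(u)^{-1}$. Then only (T1) needs checking.

**Definition.** Let $Z,Z'$ be words over an alphabet with involution. Write $Z\sqsubseteq_k Z'$ if the following holds for every set $Q$ of at most $k$ positions of $Z$. There is a nondecreasing map $x\mapsto x'$ from $Q\cup\{0,|Z|\}$ to the positions of $Z'$, sending $0$ to $0$ and $|Z|$ to $|Z'|$, such that on its domain:

- **(P1)** $Z[x,y]=Z[u,v]^{\pm1}$ implies $Z'[x',y']=Z'[u',v']^{\pm1}$, with the same sign;
- **(P2)** $y=x+1$ implies $Z'[x',y']=Z[x,y]$.

Write $Z\equiv_k Z'$ if $Z\sqsubseteq_k Z'$ and $Z'\sqsubseteq_k Z$.

The *diagram* of $Q$ records the number of positions in $Q\cup\{0,|Z|\}$, the equalities in (P1), and the letters in (P2). Words with the same set of diagrams are $\equiv_k$-related. Counting sets of diagrams gives an elementary function $\tau(\beta,k)$ such that

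$$\text{among any }\tau(\beta,k)+1\text{ words over }\{t_1,\dots,t_\beta\}^{\pm1},\text{ two are }\equiv_k\text{-related.}\tag{2}$$

Let $\#$ be a further free generator. For a tuple $\mathbf w$ in $\widehat F$, put $Z(\mathbf w)=\#w_1\#\cdots\#w_r\#$.

**Lemma 6.** *Let $\mathbf w,\mathbf w'$ have the same number of entries. Let $\mathbf f$ be a possibly empty tuple of factors of entries of $\mathbf w$, and suppose that $(\mathbf w,\mathbf f)$ solves a system of size at most $N$. If $Z(\mathbf w)\sqsubseteq_{\kappa(N)}Z(\mathbf w')$, then $(\mathbf w',\mathbf f')$ solves that system for some $\mathbf f'$ in $\widehat F$.*

*Proof.* Fix an occurrence of each $f_i$, and regard all cuts of $(\mathbf w,\mathbf f)$ as positions of $Z(\mathbf w)$. Take the map $x\mapsto x'$ for this set. Its domain includes both sides of every $\#$. By (P2), it matches the letters $\#$ of the two words in order. Now apply Lemma 5 to $T[x,y]=Z(\mathbf w')[x',y']$. ∎

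## 3. Minimal witnesses

Fix systems $U(P,X)$ and $V(P,X,Y)$ of size at most $n$, where $n\ge2$, and a tuple $p$ in $\widehat F$. Put

$$D=\{\mathbf w:\ V(\mathbf w,Y)=1\text{ has a solution in }\widehat F\}.$$

We also allow $V$ to be absent, in which case $D=\varnothing$. The set $D$ is preserved by endomorphisms of $\widehat F$.

A *witness* is a tuple $X$ in $\widehat F$ with $U(p,X)=1$ and $(p,X)\notin D$. We call $D$ *$k$-determined* if, for tuples with the same number of entries, $\mathbf w\in D$ and $Z(\mathbf w)\sqsubseteq_kZ(\mathbf w')$ imply $\mathbf w'\in D$.

**Proposition 7.** *There is an elementary function $B$ such that, if $k\ge\kappa(n)$ and $D$ is $k$-determined, then every witness of minimal norm has norm at most $B(n,k)$.*

The proof occupies §§3–5. Fix a witness $X$ of minimal norm. Put $\kappa=\kappa(n)$, and fix cuts for the solution $(p,X)$ of $U$. A factor of $X$ means a factor of one of its entries.

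**Lemma 8.** *Let $m$ be a factor of $X$, and let $z$ be a factor of $m$ with $\|z\|\ge4$. Suppose that distinct occurrences of $m$ in a reduced word always start at least $|z|$ apart. Then some occurrence of $m^{\pm1}$ in $X$ straddles a cut.*

*Proof.* Fix one copy of $z$ in $m$, and a generator $s$ not used in $(p,X)$. For a reduced word $u$, obtain $T(u)$ by replacing this copy by $s$ in every occurrence of $m$, and its mirror image by $s^{-1}$ in every occurrence of $m^{-1}$.

The replaced factors are disjoint. For copies with the same sign, this is the hypothesis. Copies of $z$ and $z^{-1}$ cannot overlap, because the overlap would be a nonempty reduced word equal to its own inverse.

Since $\|m\|\ge4$, the words $m^{\pm1}$ do not occur in $p$, so $T(p)=p$. Suppose that no occurrence straddles a cut. Then (T1) holds, and $U(p,T(X))=1$. The endomorphism $s\mapsto z$ sends $(p,T(X))$ to $(p,X)$, so $T(X)$ is a witness.

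Consider an entry $u_0z^{\pm1}u_1\cdots z^{\pm1}u_j$ with $j\ge1$ replacements. By (N2), its norm is at least $\sum\|u_i\|+2j$. Its image has norm at most $\sum\|u_i\|+j$. This contradicts minimality. ∎

Let $c$ be a nonempty cyclically reduced word. A word is *$c$-periodic* if it is a factor of a positive or negative power of $c$. Let $e(c)$ be the maximum of $|c|$ and the lengths of the $c$-periodic $p$-pieces. A $c$-periodic word of length $\ell$ then has norm at least $\ell/e(c)$.

Define

$$q=8\kappa^3,\qquad \varepsilon=\frac1{4(q+1)3^q},\qquad R_0=\varepsilon^{-q},\qquad d=(3^q)!,\qquad H=\frac{R_0(6+4dR_0)}{\varepsilon}.$$

**Lemma 9.** *Every $c$-periodic factor of $X$ has length at most $H\,e(c)$.*

*Proof.* Write $e=e(c)$. A *run* is a maximal $c$-periodic occurrence of length greater than $6e$. Two $c$-periodic occurrences that overlap in at least $|c|$ letters have a $c$-periodic union. Hence distinct runs overlap in fewer than $|c|$ letters, and each position lies in at most two runs. There are no runs in $p$.

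*Step 1: the runs of $X$ have at most $2\kappa$ different lengths.* A run that reaches an end of its entry contains a cut. For any other run $\rho$, let $m$ be $\rho$ together with its two neighbouring letters. Let $z$ be $\rho$ with $|c|$ letters removed from each end, so that $\|z\|\ge4$.

Distinct occurrences of $m$ contain distinct runs, so they start more than $|z|$ apart. By Lemma 8, some run of length $|\rho|$ contains a cut. At most $2\kappa$ runs contain a cut.

*Step 2: twisting runs.* Let $\delta:\mathbb N\to\mathbb Z$ vanish on $[0,6e]$. In each run $\rho$ of a reduced word $u$, choose a position $y$ at distance at least $|c|$ from both ends of $\rho$. The $|c|$ letters before $y$ and the $|c|$ letters after $y$ spell the same word $c_y$. Insert $c_y^{\delta(|\rho|)}$ at $y$, and let $T_\delta(u)$ be the resulting group element.

This element does not depend on the choices, because $c_ya=ac_{y+1}$, where $a$ is the letter between two consecutive eligible positions $y,y+1$. Also $T_\delta(u^{-1})=T_\delta(u)^{-1}$ and $T_\delta(p)=p$.

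If $uv$ is reduced, then $T_\delta(uv)=T_\delta(u)T_\delta(v)$ provided that

$$\delta(\ell_1+\ell_2)=\delta(\ell_1)+\delta(\ell_2)$$

for each run of $uv$ that the junction divides into parts of lengths $\ell_1,\ell_2$. There are at most two such runs. Thus, for any solution with at most $\kappa$ cuts, (T1) follows from at most $2\kappa^3$ of these *junction equations*. They involve at most $6\kappa^3$ lengths.

*Step 3: shortening.* Suppose that the longest run of $X$ has length $\ell_*>He$. Let $\Lambda$ consist of the run lengths of $X$ and the lengths in the junction equations of $(p,X)$. Then $|\Lambda|\le q$.

By Dirichlet's simultaneous approximation theorem, there is an integer $1\le R\le R_0$ such that, with $\lambda=R/\ell_*$, each $\lambda\ell$ with $\ell\in\Lambda$ is within $\varepsilon$ of an integer. The choice of $H$ gives

$$\lambda\,(6e+4deR_0)<\varepsilon.\tag{3}$$

Let $\delta(\ell)$ be an integer nearest to $\lambda\ell$. Then $\delta$ vanishes on $[0,6e]$, and $\delta(\ell_*)=R\geq 1$. Since $3\varepsilon<1$, it satisfies the junction equations.

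Put $t=d\lceil3e/|c|\rceil$, so that $3e\le t|c|\le4de$. Put $X'=T_{-t\delta}(X)$. By Lemma 5, $U(p,X')=1$.

For a run length $\ell$ of $X$, put $\ell'=\ell-t\delta(\ell)|c|$. Since $0\le\delta(\ell)\le R_0$, inequality (3) gives

$$|\lambda\ell'-\delta(\ell)|\le2\varepsilon.\tag{4}$$

We always have $\ell'>6e$. This is clear if $\delta(\ell)=0$, and follows from (3) and (4) otherwise.

So $X'$ is obtained by deleting $t\delta(\ell)$ periods from each run of length $\ell$, at distance at least $3e$ from its ends. The result is reduced, and the ends of the runs and their neighbouring letters are unchanged. The runs of $X'$ are therefore exactly the runs of $X$, with the new lengths $\ell'$.

Each nonempty deleted block has norm at least $3$, and at least one is deleted. By (N1) and (N2), $\|X'\|<\|X\|$. Hence $(p,X')\in D$. If $V$ is absent, this is already a contradiction.

*Step 4: undoing the shortening.* Choose a solution $(p,X',Y')$ of $V$, and cuts for it. Introduce an unknown $\xi_j$ for each length $j$ that occurs in its junction equations or is a run length of $X'$. There are at most $q$ unknowns. Consider the integer linear system $M\xi=b$ consisting of:

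- the junction equations, with $\xi_j$ in place of $\delta(j)$;
- the equations $\xi_j=0$ for $j\le6e$;
- the equations $\xi_{\ell'}=\delta(\ell)$ for the run lengths $\ell$ of $X$.

In each row of $M$ the absolute values sum to at most $3$. So all minors of $M$ have absolute value at most $3^q$. By (3) and (4), the real vector $\eta_j=\lambda j$ satisfies every equation with error at most $2\varepsilon$.

The system is consistent. Otherwise, with $r=\operatorname{rank}M$, the augmented matrix would have a nonzero integer minor of order $r+1$. Replacing $b$ by $b-M\eta$ does not change this minor, since all minors of $M$ of order $r+1$ vanish. Expanding along that column bounds its absolute value by $(q+1)3^q\cdot2\varepsilon=1/2$, which is impossible.

By Cramer's rule, there is a rational solution $\xi$ with $d\xi$ integral. Put $\delta'(j)=t\xi_j$ where this is defined, and $\delta'(j)=0$ elsewhere. Then $T_{\delta'}$ fixes $p$ and sends $X'$ to $X$. By Lemma 5, $V(p,X,T_{\delta'}(Y'))=1$. This contradicts $(p,X)\notin D$. ∎

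**Lemma 10.** *Let $m$ be a factor of $X$ with $\|m\|>6H$. Then:*

*(a) distinct occurrences of $m$ in any word start at least $|m|/H$ apart;*

*(b) some occurrence of $m^{\pm1}$ in $X$ straddles a cut.*

*Proof.* (a) Otherwise $m$ is a prefix of a positive power of a word $c$ with $|c|<|m|/H$. The word $c$ is cyclically reduced, since $c^2$ is a prefix of $m$. Lemma 9 gives $|m|\le He(c)$, so $e(c)>|c|$.

Hence some piece $\pi$ of length $e(c)$ is a factor of a positive power of $c$. Let $c'$ be its prefix of length $|c|$. Every factor of $m$ of length at most $e(c)$ occurs in $c'\pi$, and so has norm at most $2$. Thus $\|m\|\le2H$, a contradiction.

(b) Since $|m|>H$, we can divide $m$ into at most $2H$ factors of length at most $|m|/H$. One of them has norm at least $4$. Apply (a) and Lemma 8. ∎

## 4. Tiles

A *marker set* is a finite, inverse-closed set of nonempty reduced words, none of which is a proper factor of another. Fix such a set. The marker occurrences in any word are linearly ordered, with both endpoints strictly increasing.

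A *tile* is a reduced word with exactly two marker occurrences, one a prefix and the other a suffix. Tiles form an alphabet, on which inversion is an involution without fixed points.

A reduced word $Z$ is *tiled* if it begins and ends with markers and has at least two marker occurrences. Each two consecutive marker occurrences span a tile. These are all the occurrences of tiles in $Z$, and their sequence is the *code* $W(Z)$.

Conversely, call a nonempty sequence of tiles $W=A_1\cdots A_l$ *admissible* if the last marker of each $A_i$ equals the first marker of $A_{i+1}$. Overlapping the tiles along these markers gives a word $\langle W\rangle$. It is reduced, because any two adjacent letters lie in a common tile. Clearly $\langle W^{-1}\rangle=\langle W\rangle^{-1}$.

The code of $\langle W\rangle$ is $W$. Indeed, an additional marker occurrence could neither contain nor lie within one of the given marker occurrences. It would therefore lie within some $A_i$, contrary to the definition of a tile.

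**Lemma 11.** *Let $Z,Z'$ be tiled. Suppose that each position of $Z$ lies in at most $\sigma$ marker occurrences, and put $k'=(k+2)(\sigma+3)$. If $W(Z)\sqsubseteq_{k'}W(Z')$, then $Z\sqsubseteq_kZ'$.*

*Proof.* Write $W(Z)=A_1\cdots A_l$, and let $Q$ be a set of at most $k$ positions of $Z$. The tiles containing a position $x$ form a consecutive block $A_{i(x)},\dots,A_{j(x)}$. Consecutive tiles intersect in a marker, so this block has at most $\sigma+1$ tiles.

For each $x\in Q\cup\{0,|Z|\}$, select this block, and also $A_{j(x)+1}$ if it exists. At most $k'$ positions of $W(Z)$ are adjacent to selected letters. Apply the hypothesis to these positions. Each selected tile gets an identical copy in $W(Z')$. The copying preserves order, adjacency, and the first and last tiles.

Let $x'$ be the position corresponding to $x$ in the copy of its block. The endpoints of $Z$ go to the endpoints of $Z'$.

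Take $x\le y$ in $Q\cup\{0,|Z|\}$. The tiles that start after $x$ and end before $y$ are the $A_h$ with $j(x)<h<i(y)$.

*If there are no such tiles,* the blocks of $x$ and $y$ together form one consecutive block of selected tiles. Hence $x'\le y'$ and $Z'[x',y']=Z[x,y]$. In particular, (P2) holds.

*Otherwise,* let $G=A_{j(x)+1}\cdots A_{i(y)-1}$. The endpoints of $G$ in $W(Z)$ are among the chosen positions. The corresponding factor $G'$ of $W(Z')$ is nonempty, since $A_{j(x)+1}$ is selected. Write

$$Z[x,y]=\alpha\,\langle G\rangle\,\omega.$$

Here $\alpha$ runs from $x$ to the start of the last marker of $A_{j(x)}$, and $\omega$ runs from the end of the first marker of $A_{i(y)}$ to $y$. The copies of these two tiles are adjacent to $G'$. Hence $x'\le y'$ and

$$Z'[x',y']=\alpha\,\langle G'\rangle\,\omega.$$

Which case occurs depends only on the word $Z[x,y]$, and so does the triple $(\alpha,G,\omega)$. Inverting the word replaces this triple by $(\omega^{-1},G^{-1},\alpha^{-1})$. Thus (P1) is immediate in the first case, and in the second it follows from (P1) for the codes. ∎

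## 5. Proof of Proposition 7

We encode the minimal witness at many scales and find two scales whose codes have the same patterns. Decoding the coarse code with the fine tiles gives another witness, which is smaller unless $X$ was already small.

Put $Z=Z(p,X)$, and let $h\le n+1$ be the number of letters $\#$ in $Z$. Each $\#$ counts as one piece.

For an integer $L>6H$, define a marker set as follows. At each cut of $X$, take the shortest factor of norm $L$ that starts there and the shortest that ends there, within that entry, when they exist. Add their inverses. Discard any of these words that has another as a proper factor. Finally add $\#^{\pm1}$.

Then $Z$ is tiled. Let $W_L$ be its code, and put

$$\sigma=(4\kappa+2)(H+1),\qquad\beta=\kappa(\sigma+1).$$

**(i)** *In any word, each position lies in at most $\sigma$ marker occurrences.*

There are at most $4\kappa+2$ markers. By Lemma 10(a), each has at most $H+1$ occurrences containing a given position. For $\#^{\pm1}$ this is trivial.

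**(ii)** *Every tile of $Z$ has norm at most $3L$.*

Let $u$ be a factor of $Z$ that contains no $\#$ and has $\|u\|\ge2L$. It is a factor of $X$, so by Lemma 10(b) some occurrence of $u^{\pm1}$ straddles a cut. The part on one side of the cut has norm at least $L$, so it contains a marker. Hence factors without markers have norm less than $2L$. Deleting the first and last letters of a tile leaves such a factor.

**(iii)** *Up to inversion, at most $\beta$ different tiles occur in $Z$.*

A tile containing $\#$ contains an end of an entry, which is a cut. Any other tile has norm at least $L$, so by Lemma 10(b) it or its inverse has an occurrence containing a cut. By (i), each cut lies in at most $\sigma+1$ tiles.

**(iv)** $|W_L|\le h+2\sigma\|Z\|/L$.

List the marker occurrences other than $\#$ in order. By (i), the $j$-th and the $(j+\sigma)$-th are disjoint. So they form $\sigma$ families of disjoint factors of norm $L$. By (N3), each family has at most $\|Z\|/(L-1)$ members.

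Now put

$$k'=(k+2)(\sigma+3),\qquad \tau=\tau(\beta,k'),\qquad L_j=(6H+1)(12\sigma)^j\quad(0\le j\le\tau).$$

Using (iii), rename the letters of each $W_{L_j}$ injectively into $\{t_1,\dots,t_\beta\}^{\pm1}$, respecting inversion. By (2), the renamed codes are $\equiv_{k'}$-related for two of these scales, say $L<L'$. In particular they use the same letters.

Read the renamed $W_{L'}$ as a sequence of tiles of scale $L$. This gives a word $W'$ with

$$W'\equiv_{k'}W_L,\qquad |W'|=|W_{L'}|.$$

By (P2), every two-letter factor of $W'$ occurs in $W_L$, so $W'$ is admissible. Put $Z'=\langle W'\rangle$. By (i) and Lemma 11, applied in both directions, $Z'\equiv_kZ$.

Let $p$ have $r$ entries. No marker occurs inside them, so the first $r$ letters of $W_L$ are the tiles $\#p_i\#$. By (P2), $W'$ and $W_L$ have the same first letter, the same last letter, and the same first $r$ letters. Thus $Z'$ begins with $\#p_1\#\cdots\#p_r\#$ and ends with $\#$.

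Since $k\ge4n^2\ge2(h+1)$, the relation $Z'\equiv_kZ$ shows that $Z'$ has exactly $h$ letters $\#$ and no letter $\#^{-1}$. Therefore $Z'=Z(p,X')$ for some tuple $X'$ in $\widehat F$.

By Lemma 6 and $Z\sqsubseteq_kZ'$, we have $U(p,X')=1$. Since $D$ is $k$-determined and $Z'\sqsubseteq_kZ$, we have $(p,X')\notin D$. So $X'$ is a witness. Minimality, (ii), (iv), and $L'\ge12\sigma L$ now give

$$\|Z\|\le\|Z'\|\le3L\,|W_{L'}|\le3Lh+\frac{6\sigma L}{L'}\|Z\|\le3Lh+\tfrac12\|Z\|.$$

Hence $\|X\|\le B(n,k):=6(n+1)L_\tau$. The formulas defining the constants show that $B$ is elementary. ∎

## 6. Proofs of Theorems 1 and 2

We apply Proposition 7 twice. The first application has $D=\varnothing$, which is $k$-determined for every $k$. Put $K_1=B(n,\kappa(n))$.

**Corollary 12.** *Suppose that a system $E(\mathbf w,Y)=1$ of size at most $n$ has a solution $Y$ in $\widehat F$. Then it has a solution whose entries are products of factors of the $w_i^{\pm1}$, with at most $K_1$ factors in total.*

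*Proof.* Proposition 7 gives a solution with $\|Y\|_{\mathbf w}\le K_1$. Apply the retraction that kills all generators not used in $\mathbf w$. ∎

**Corollary 13.** *For every $V$ of size at most $n$, the set $D$ is $\kappa(3nK_1)$-determined.*

*Proof.* Let $\mathbf w\in D$. By Corollary 12, $V(\mathbf w,Y(\mathbf f))=1$, where $\mathbf f$ consists of at most $K_1$ factors of entries of $\mathbf w$, and $Y(\cdot)$ is a tuple of words of total length at most $K_1$. This is a system in $(\mathbf w,\mathbf f)$ of size at most $3nK_1$. Apply Lemma 6. ∎

### Proof of Theorem 2

Suppose that $F\models\theta(p)$. A witness in $F$ is also a witness in $\widehat F$, because $\widehat F$ retracts onto $F$. By Proposition 7 and Corollary 13, there is a witness $X$ in $\widehat F$ with

$$\|X\|\le K_2:=B\big(n,\kappa(3nK_1)\big).$$

It remains to remove the letters of $S$. Write $X=\Omega(\mathbf f,\mathbf s)$, where $\Omega$ is a tuple of words of total length at most $K_2$, the $f_i$ are $p$-pieces in $F$, and the $s_i$ are the distinct generators from $S$ used in $X$.

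Choose distinct $a,b\in\Sigma$. Let $\nu$ be maximal such that $a^\nu$ is a $p$-piece. Put $N=\kappa(3nK_2)+1$ and

$$g_i=b\prod_{j=(i-1)N+1}^{iN}\big(a^{\nu+j}b\big),\qquad X^*=\Omega(\mathbf f,\mathbf g).$$

The tuple $X^*$ lies in $F$ and satisfies $U(p,X^*)=1$. Moreover,

$$\|X^*\|\le K:=K_2\big(1+N(NK_2+2)\big).$$

Suppose that $V(p,\Omega(\mathbf f,\mathbf g),Y)=1$ for some $Y$ in $F$. Regard this as a system in $(p,\mathbf f,\mathbf g,Y)$. Its size is at most $3nK_2$, so Lemma 5 gives fewer than $N$ cuts.

Put $m_j=ba^{\nu+j}b$. A position in a reduced word touches at most one maximal block of letters $a^{\pm1}$. So each cut is straddled by at most one occurrence of a word $m_j^{\pm1}$. For each $i$ we can therefore choose $j(i)$, with $(i-1)N<j(i)\le iN$, such that no occurrence of $m_{j(i)}^{\pm1}$ straddles a cut.

For all $i$, replace the middle block of every occurrence of $m_{j(i)}^{\pm1}$ by $s_i^{\pm1}$. By Lemma 5, the result is again a solution. The replacement fixes $p$ and $\mathbf f$, and sends $g_i$ to $g_i's_ig_i''$ with $g_i',g_i''\in F$.

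Now apply the endomorphism $s_i\mapsto(g_i')^{-1}s_i(g_i'')^{-1}$ fixing the other generators. This yields a solution of $V(p,X,Y)=1$ in $\widehat F$, a contradiction. So $X^*$ is a witness in $F$. The bound $K$ is an elementary function of $n$. ∎

### Proof of Theorem 1

By Theorem KM, it suffices to treat a single formula (1). In it, substitute

$$X_i=\prod_{j=1}^{K}u_{ij}^{-1}u_{ij}',\qquad Y_i=\prod_{j=1}^{2KK_1}v_{ij}^{-1}v_{ij}'.$$

Quantify the variables $u,u'$ existentially and the variables $v,v'$ universally. The result $\theta^*$ is conjunctive. It is equivalent to $\theta$ over $F$, since the substitutions are surjective.

Now restrict the quantifiers to $\operatorname{Pref}(p)$. The identity and every $p$-piece have the form $u^{-1}u'$ with $u,u'\in\operatorname{Pref}(p)$. Conversely, each such element has norm at most $2$.

If $\theta(p)$ holds, the witness from Theorem 2 has the displayed form. So the restricted $\theta^*(p)$ holds.

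Conversely, suppose that the restricted $\theta^*(p)$ holds. It supplies a tuple $X$ with $U(p,X)=1$ and $\|X_i\|_p\le2K$ for all $i$. If $V(p,X,Y)=1$ were solvable, Corollary 12 with $\mathbf w=(p,X)$ would give a solution in $F$ with $\|Y\|_p\le2KK_1$. That solution has the displayed form with $v,v'\in\operatorname{Pref}(p)$, contradicting the restricted formula. Hence $\theta(p)$ holds. ∎

The passage from $\theta$ to $\theta^*$ takes elementary time and does not use Theorem KM.

## 7. Consequences

### Proof of Corollary 3

(a) Fix $\Psi$ from Theorem 1, and present the input as the string $Z(p)$. A prefix is specified by its two end positions in this string. So each restricted quantifier becomes an AND or OR gate of polynomial fan-in.

It remains to test a fixed system of equations on given factors of the input. For each solution, record the number of cuts in each entry and which segments are equal or mutually inverse. Only finitely many records occur. By Lemma 5, a tuple is a solution if and only if it can be subdivided so as to satisfy the equalities of one of these records.

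The test is thus an OR, over polynomially many choices of positions, of ANDs of letter comparisons. The resulting circuits are logspace-uniform and have constant depth and polynomial size. They can be evaluated with a fixed number of pointers, hence in logarithmic space.

This argument needs only the existence of the conjunctive form [3], not its computability.

(b) For a sentence $\theta$, the restricted quantifiers of $\theta^*$ range over $\Sigma\cup\{1\}$. So $\theta^*$ can be evaluated in time exponential in its length. The set $\{x:\exists y\ U(x,y)=1\}$ fails to be contained in $\{x:\exists z\ V(x,z)=1\}$ exactly when the conjunctive sentence $\exists x,y\,\forall z\,(U=1\wedge V\ne1)$ is true.

(c) Lee [12] constructed a word $v(x_1,\dots,x_4)$ with two properties. It vanishes on a tuple in $F$ only if the tuple generates a cyclic group. Any two tuples on which it takes the same nontrivial value are simultaneously conjugate.

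For distinct $a,b\in\Sigma$, the map $(x,y)\mapsto v(a,b,x,y)$ is therefore injective, since only $1$ centralizes both $a$ and $b$. By Ferrante and Rackoff [13, Chapter 8], the first-order theory of an injection $M^2\to M$, with $M$ infinite, is never decidable in elementary time. Hence neither is the theory of $F$. By (b), an elementary algorithm as in Theorem 1 or Theorem KM would decide this theory in elementary time. ∎

### Proof of Theorem 4

A Boolean combination of formulas (1) equivalent to the given formula exists by [3, §6]. It can be found by enumeration, because the theory of $\Gamma$ is decidable [4].

Let $\pi:F(\Sigma)\to\Gamma$ be the projection. We use the theorem of Rips and Sela [14], in the form stated in [3, §6]. Given a finite system $V=1$ over $\Gamma$, one can compute finitely many finite systems $E_i(T)=1$ over $F(\Sigma)$, tuples of words $\rho_i(T)$, and quasigeodesic constants, such that:

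- if $t$ solves $E_i$, then $\pi(\rho_i(t))$ solves $V$;
- every solution of $V$ arises in this way with the entries of $\rho_i(t)$ labelling quasigeodesics with these constants.

Suppose that $V(\mathbf w,Y)=1$ in $\Gamma$, and choose such $i$ and $t$. Let $\tilde{\mathbf w}$ be the part of $\rho_i(t)$ that lifts $\mathbf w$. Add to $E_i$ the equations saying that this part of $\rho_i(T)$ equals $\tilde{\mathbf w}$, and apply Corollary 12 with parameters $\tilde{\mathbf w}$ and $\Sigma$.

Projecting gives a solution $(\mathbf w,Y')$ of $V$. Each entry of $Y'$ is a product of boundedly many generators, images of prefixes of $\tilde{\mathbf w}$, and their inverses. By stability of quasigeodesics, the image of each prefix of $\tilde w_j$ lies within a computable distance of any geodesic from $1$ to $w_j$.

Thus each entry of $Y'$ is a product of $C$ elements $v^{-1}v'$ with $v,v'\in\operatorname{Pref}(\mathbf w)$, where $C$ is computable from $V$. Substituting such products for $Y$ in (1), with $\mathbf w=(P,X)$, proves the theorem. ∎

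I do not know whether the existential block can also be bounded in every torsion-free hyperbolic group.
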